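# Nash's rationality conjecture for open 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the interior of every compact connected smooth 4-manifold with nonempty boundary is diffeomorphic to the real locus of a smooth affine variety that is rational over $\mathbb R$. Nash's rationality conjecture, which is false for closed 4-manifolds, therefore becomes true once a point is removed, and every closed connected 4-manifold is a connected summand of the real locus of a smooth projective rational fourfold. The proof attaches handles by birational modifications. Their cores are obtained by contracting families of real rational curves.

*Keywords:* real algebraic models, rational varieties, Nash conjecture, handle decompositions, rational curves, dilatations.

## 1. Introduction

In [Na], J. Nash showed that every closed connected manifold is a component of a real algebraic variety, and A. Tognoli removed the other components in [To]. Nash also conjectured that the variety can be chosen rational. For smooth projective varieties this is false. It contradicts a theorem of A. Comessatti for surfaces ([Co]), J. Kollár disproved it for threefolds ([Ko2]), and C. Viterbo and Y. Eliashberg showed that no closed hyperbolic manifold of dimension at least three has such a model ([Kh]).

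Weaker forms hold in dimension three. R. Benedetti and A. Marin constructed singular rational models in [BM], and Kollár constructed smooth nonprojective ones in [Ko3]. The differentiable analogue, in which only smooth blow-ups and blow-downs are asked for, was proved in dimension three in [AK2] and [BM], and in general by G. Mikhalkin in [Mi]. We refer to [Ma] for a survey. For noncompact manifolds, S. Akbulut and H. King showed that those with a nonsingular algebraic model are the interiors of compact manifolds with boundary ([AK1]). Their construction gives no control of the birational type. Rational models of open manifolds have been studied mainly for the plane ([DM], [BD]).

In this article we settle the noncompact case in dimension four. We show that a smooth 4-manifold without compact component is the real locus of a smooth affine rational variety if and only if it is the interior of a compact manifold with boundary (Theorem 5.3). It follows that every closed connected 4-manifold, hyperbolic or not, is a connected summand of the real locus of a smooth projective rational fourfold. It is also homeomorphic to the real locus of a rational variety with at most one singular real point (Corollary 5.4). We do not treat dimensions greater than four.

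To reach this result, we embed the manifold in a rational fourfold one layer of handles at a time. The main point is that a handle can be attached, after a birational modification, as soon as its attaching sphere is homologous to zero modulo 2 in the complement of what has been built (Theorem 4.2). The sphere then bounds a manifold, which differentiable blow-ups and blow-downs turn into a disc. We realize each blow-down by approximating the fibres of the exceptional divisor with rational curves, as Kollár does in [Ko3] for the core of a Möbius band. We then use an affine dilatation in place of a flop. This keeps the variety projective and alters the real locus only outside the part we wish to keep.

Section 2 contains the dilatation and a first application, which turns maps into framed embeddings. Section 3 is devoted to families of rational curves. We attach handles in Section 4 and prove the main results in Section 5.

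## 2. Rational models and dilatations

We first fix the class of varieties with which we work. We then show that a smooth variety mapping birationally onto a subvariety of one of them can be embedded in another, without disturbing a given compact set (Proposition 2.3).

Varieties are integral and quasi-projective over $\mathbb R$, manifolds are $C^\infty$, and homology has coefficients in $\mathbb Z/2$. Resolutions of singularities are isomorphisms over the smooth locus. We use freely the Stone–Weierstrass theorem for sections of algebraic vector bundles, and the fact that the real locus of a variety lies in an affine open subset ([BCR]). A *general* form or section is one of large degree chosen outside a set of measure zero. General choices are thus compatible with approximation and with Bertini's theorems.

**Definition 2.1.** A *model* is a smooth projective variety $X$ with a birational map $X\dashrightarrow\mathbb P^4$. A prime divisor of $X$ is *bad* if this map contracts it and it is not geometrically irreducible. Let $P\subset X(\mathbb R)$ be compact.

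- $X$ is *good along* $P$ if no bad divisor meets $P$.
- $X$ is *good* if it is good along $X(\mathbb R)$ and no prime divisor of $\mathbb P^4$ is mapped into a bad divisor.
- A *modification away from* $P$ is a model $X'$ such that $X\dashrightarrow X'$ is an open immersion near $P$. We then regard $P$ as a subset of $X'(\mathbb R)$.

Some restriction of this kind is needed in Section 3. Indeed, regular maps $S^1\times S^1\to S^2$ are null-homotopic ([BCR], Chapter 13), because of the two conjugate rulings of the quadric.

**Lemma 2.2.** *A model that is good along $P$ has a good modification away from $P$.*

*Proof.* Let $D$ be the union of the bad divisors. We blow up only over $D$. First extract the finitely many prime divisors of $\mathbb P^4$ whose centre lies in $D$, and make the preimage of $D$ a simple normal crossing divisor over $\mathbb C$. Then blow up $G\cap\overline G$, successively, for each pair $G\ne\overline G$ of conjugate components. The strict transforms of $G$ and $\overline G$ are disjoint, so they have no real point. Each centre is smooth, so each new geometric component is either real or disjoint from its conjugate. ∎

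The next construction is a dilatation, as in Néron's smoothening process ([BLR], Chapter 3).

**Proposition 2.3.** *Let $X$ be a model that is good along $P$. Let $\Delta$ be a smooth, affine, geometrically irreducible variety of dimension $d\in\{2,3\}$, with a birational map to a closed subvariety $\Sigma\subset X$. Assume that:*

*(a) at every point of $P\cap\Sigma$, the map $\Sigma\dashrightarrow\Delta$ is a local isomorphism, and the normal bundle of $\Sigma(\mathbb R)$ is framed along $P\cap\Sigma$;*

*(b) no prime divisor of $\Delta$ is mapped into a bad divisor, and those along which $\Delta\dashrightarrow\Sigma$ is not a local isomorphism are geometrically irreducible.*

*Then there is a modification $X'$ away from $P$ in which $\Delta$ is a locally closed subvariety, with $\Delta\cap P=\Sigma\cap P$. No bad divisor meets $P\cup\Delta$, and the framing extends to $\Delta(\mathbb R)$.*

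*Proof.* **(i) An affine chart.** Put $c=4-d$. Let $\Sigma_0\subset\Sigma$ be the open set on which the map to $\Delta$ is an open immersion. We make three general choices in turn:

- a form vanishing on $\Sigma\setminus\Sigma_0$ and positive on $P$, whose nonvanishing locus we call $U$;
- functions $y_1,\dots,y_c\in\mathbb R[U]$ vanishing on $\Sigma$, whose differentials approximate the given coframing;
- a function $h\in\mathbb R[\Delta]$, positive on $P\cap\Sigma$, that vanishes on $\Delta\setminus(\Sigma\cap U)$ and wherever the $dy_j$ are dependent.

By (b) and Bertini's theorem, the divisor of $h$ is reduced and its components are geometrically irreducible. Lift $h$ to a function on $U$ that is positive on $P$, adding squares of equations of $\Sigma$ if necessary. Replace $U$ by $\{h\ne0\}$. Then $P\subset U$ and $\Sigma\cap U=\Delta_h$, and the $y_j$ generate the conormal module of $\Sigma\cap U$.

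**(ii) The dilatation.** Choose a finitely generated subalgebra $A\subset\mathbb R[U]$ that contains $h$ and the $y_j$, satisfies $A_h=\mathbb R[U]$, and has image $\mathbb R[\Delta]$ in $\mathbb R[\Delta_h]$. It suffices to take lifts of generators of $\mathbb R[\Delta]$, together with generators of $\mathbb R[U]$ multiplied by a power of $h$. Let $D$ be the union of the bad divisors. We also put in $A$ functions vanishing on $D$ whose restrictions define the closure of $D\cap\Delta_h$ in $\Delta$.

Let $\mathfrak a$ be the kernel of $A\to\mathbb R[\Delta]$. For some $m\geq1$ we have $h^m\mathfrak a\subset(y_1,\dots,y_c)+\mathfrak a^2$. Set
$$A'=A\left[\frac{\mathfrak a}{h^m},\ \frac{y_1}{h^{2m}},\dots,\frac{y_c}{h^{2m}}\right]\subset\mathbb R[U].$$
The new generators vanish on $\Sigma$ and generate the kernel $\mathfrak a'$ of $A'\to\mathbb R[\Delta]$. Dividing the inclusion above by $h^{2m}$ shows that $\mathfrak a'/\mathfrak a'^2$ is generated by the $c$ elements $y_j/h^{2m}$. As $A'$ is a domain of dimension $d+c$, the variety $\operatorname{Spec}A'$ is smooth along $\Delta$, and these elements frame its conormal bundle. Moreover $A'_h=\mathbb R[U]$. Let $X'$ be a smooth projective compactification of the smooth locus of $\operatorname{Spec}A'$.

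**(iii) Bad divisors.** Suppose that a bad divisor $G$ of $X'$ meets $\Delta$. Then it contains a prime divisor $C$ of $\Delta$. If $G$ meets $U$, then $C$ lies in the closure of $D\cap\Delta_h$, which contradicts (b). Otherwise $G$ is a component of $\{h=0\}$. Then $C$ is geometrically irreducible and $dh\ne0$ at its general point. So only one geometric component of $\{h=0\}$ contains $C$, and $G$ is geometrically irreducible, again a contradiction. ∎

If $N\subset X(\mathbb R)$ is a compact 4-dimensional submanifold with boundary, we call $X(\mathbb R)\setminus\operatorname{int}N$ its *exterior*.

**Proposition 2.4.** *Let $X$ be a good model and $N\subset X(\mathbb R)$ a compact 4-manifold. Let $Q$ be a compact manifold of dimension $d\in\{2,3\}$ whose boundary is a nonempty framed submanifold $T\subset\partial N$. Suppose that the inclusion of $T$ extends to a continuous map from $Q$ to the exterior of $N$. Then, in some good modification away from $N$, it extends to a framed embedding of $Q$ in the exterior of $N$.*

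*Proof.* We realize a thickening of $Q$ in a variety that is finite over $X$. We then cut out $Q$, together with a parallel copy, by an equation that has no complex solution over $N$.

Take a collar $\partial N\times[0,3]$ in the exterior and put $P=N\cup(\partial N\times[0,2])$ and $R=Q\times[-1,1]$. Using the first vector of the framing, we obtain a smooth map $\Phi:R\to X(\mathbb R)$ that is a product embedding on a collar $T\times[0,3]\times[-1,1]$ and sends the rest of $R$ outside $P$.

**(i) A finite morphism.** Embed $R$ in some $\mathbb R^m$. Together with $\Phi$ and the Gauss map, this embeds $R$ in the real locus of $X\times\mathrm{Gr}\times\mathbb P^m$. The normal bundle is the restriction of the algebraic bundle $\mathcal E=T_X\oplus T_{\mathrm{Gr}}\oplus\mathcal Q$, where $\mathcal Q$ is the universal quotient. Near $R$, approximate a smooth section of $\mathcal E$ that cuts out $R$ by a general section of a high twist of $\mathcal E$. Its zero locus $V$ is smooth, projective and geometrically irreducible of dimension $d+1$. It contains a copy of $R$ on which the projection $\Psi:V\to X$ is $C^1$-close to $\Phi$.

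The sections take independent values at any five points. Hence the 5-tuples of distinct points lying in a common fibre of $\Psi$ form a set of dimension at most 4, so $\Psi$ is finite. For the same reason, Bertini's argument shows that the complement of the diagonal in $V\times_XV$ is geometrically irreducible of dimension $2d-2$.

Let $X^\circ\supset X(\mathbb R)$ be an affine open set missing the bad divisors, and put $V^\circ=\Psi^{-1}(X^\circ)$.

**(ii) The equation.** Let $R_0\subset\operatorname{int}R$ be obtained by rounding the corners of $(Q\setminus T\times[0,1))\times[-\frac12,0]$. Choose $\theta\in\mathbb R[V^\circ]$ that is $C^1$-close on $R$ to a regular equation of $\partial R_0$, positive outside $R_0$. Let $K_0\subset\operatorname{int}R$ be a compact neighbourhood of $R_0$, and put
$$K_1=\{v\in V(\mathbb C):\Psi(v)\in P\}\setminus\operatorname{int}R .$$
The set $K_1$ is compact. Indeed $\Psi$ is an immersion at the points of $R$ over $P$, so nearby non-real points have non-real images.

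For each $x\in X(\mathbb R)$, some element of $\mathbb R[V^\circ]$ equals 0 on $K_0\cap\Psi^{-1}(x)$ and 2 on $K_1\cap\Psi^{-1}(x)$. It stays within $\frac14$ of these values over a neighbourhood of $x$. Gluing by a polynomial approximation of a partition of unity on $X(\mathbb R)$ gives $\chi\in\mathbb R[V^\circ]$ with $|\chi|<\frac12$ on $K_0$ and $|\chi|>\frac32$ on $K_1$.

For large $l$, the function $\theta+\chi^{2l}$ has no zero on $K_1$, and its zero set in $R$ is $C^1$-close to $\partial R_0$. Let $\Delta\subset V^\circ$ be the zero locus of a general small perturbation of it, and let $\Sigma$ be the closure of $\Psi(\Delta)$.

**(iii) Conclusion.** A point of $P\cap\Sigma$ has exactly one complex preimage in $\Delta$, and the finite morphism $\Psi$ is an immersion there. The set $P\cap\Sigma$ is close to the product of $T$ with an arc, so it is framed. This gives condition (a) of Proposition 2.3.

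Since $\Psi$ is finite, it has corank at most 1 outside codimension 2. The general hypersurface $\Delta$ is therefore immersed outside codimension 2. By (i) and Bertini's theorem, its double locus is finite if $d=2$ and geometrically irreducible if $d=3$. This gives (b).

In the model provided by Proposition 2.3, the face of $\partial R_0$ near $Q\times\{0\}$ is embedded and framed, and it meets $P$ only in its collar. A small isotopy joins it to $T\times[0,\frac32]$. We finish with Lemma 2.2. ∎

## 3. Approximating a circle bundle by rational curves

Throughout this section $X$ is a good model, $Z$ is a point or a circle, and $\nu\subset Z\times\mathbb R^3$ is a plane bundle. We put $E=\mathbb P(\nu)$ and fix an embedding $g:E\times(-1,1)\to X(\mathbb R)$. We wish to replace the fibres of $E$ by rational curves. For a single loop this is a theorem of J. Bochnak and W. Kucharz ([BK]). The control of a denominator by a congruence, used in step (iii) below, also appears in [Ba].

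Let $\mathcal M$ be the scheme of pairs consisting of a plane $\Pi\subset\mathbb A^3$ and a morphism $f:\mathbb P(\Pi)\to X$ that avoids the bad divisors and has $f^*T_X\otimes\mathcal O(-2)$ ample. By standard deformation theory ([Ko1], II.3), $\mathcal M$ and its evaluation map are smooth. The morphisms that are not embeddings form a subset of codimension at least 2.

**Lemma 3.1.** *After an arbitrarily $C^1$-small perturbation of $g$, its restrictions to the circles $E_z\times\{s\}$, for $z\in Z$ and $|s|$ small, are the real parts of a smooth family of points of $\mathcal M(\mathbb R)$.*

*Proof.* **(i) Equations.** Let $X^\circ\subset\mathbb A^m$ be an affine open subset of $X$ that contains $X(\mathbb R)$ and misses the bad divisors. Write the map to $\mathbb P^4$ as $\varphi=(\varphi_0,\dots,\varphi_4)$ with $\varphi_i\in\mathbb R[X^\circ]$. Write its inverse as $\rho=F/\delta$, where $\delta$ and the $m$ components of $F$ are forms of the same degree. Thus
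$$F(\varphi(x))=\delta(\varphi(x))\,x\qquad(x\in X^\circ).$$
Take the common factor of the $\varphi_i$ and the denominator $\delta$ general. A component $D_j$ of $\{\delta\circ\varphi=0\}$ is then either contracted by $\varphi$ or produced by one of these general choices. Hence every $D_j$ is geometrically irreducible.

**(ii) A closed family of divisors.** We may assume that $\nu$ and $g$ are analytic. Then $g$ extends holomorphically to an annulus around the real circle in each $\mathbb P(\nu_z\otimes\mathbb C)$. Put $a=\delta\circ\varphi\circ g$. Call a zero of $a$ *ordinary* if the fibre meets $\bigcup D_j$ there transversally at a smooth point. Failure is a condition of complex codimension 2. After a general perturbation, the non-ordinary zeros for $s=0$ are therefore isolated in the complexification of $E$.

Suppose that $Z$ is a circle. Orient it and cut it into short arcs, at points over which all zeros are ordinary. Over each arc, and for small $s$, the zeros of $a$ in a suitable thinner annulus form a family of divisors of constant degree. At a cut point the two families have the same real zeros. They may differ by conjugate pairs, which *end* or *begin* there.

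For each $j$, the number of zeros mapping to $D_j$ is the same at both ends of an arc. Summing around $Z$, the numbers of real zeros cancel. So as many pairs end on $D_j$ as begin on it, and we match them.

Since $D_j$ is geometrically irreducible, the jets of complex arcs meeting it in an ordinary way form a connected manifold. We can therefore prolong each ending pair along $Z$, together with a jet of a map to $X^\circ$, until it joins its partner smoothly. We keep the prolonged points non-real, distinct from the other zeros, and distinct from the isotropic points $|x|^2=0$ of the fibre. If $Z$ is a point, no prolongation is needed.

We obtain, for $z\in Z$ and $|s|\le\varepsilon$, a smooth family of real binary forms $w$ on $\nu_z$ and of morphisms $\gamma:\{w^2=0\}\to X^\circ$, such that:

- $\delta\circ\varphi\circ\gamma$ is $w$ times a unit;
- near the real circle, $w$ and $a$ have the same divisor, and $\gamma$ is the restriction of $g$.

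The degree of $w$ is even. We regard forms of even degree as functions by dividing them by a power of $|x|^2$, and we normalize $w$ so that $a/w>0$ on $E$.

**(iii) Interpolation.** Choose a smooth family $u$ of quintuples of forms with $u\equiv\varphi\circ\gamma$ modulo $w^2$. The function $(u-\varphi\circ g)/w^2$ is smooth on $E\times[-\varepsilon,\varepsilon]$. Subtracting from $u$ the product of $w^2$ and a fibrewise polynomial approximation of this function, we make it $C^1$-small.

Then $\delta(u)/w$ and $F(u)/w$ are forms, and the first does not vanish at the zeros of $w$. On $E\times[-\varepsilon,\varepsilon]$ they are $C^1$-close to $a/w$ and $(a/w)g$. So $\rho\circ u$ is a family of regular maps to $X^\circ$ near the real circle and near the zeros of $w$, and it is $C^1$-close to $g$.

**(iv) The remaining points.** As $X$ is good, the points of $\mathbb P^4$ where $\rho$ is undefined or lands in a bad divisor lie in a closed set of complex codimension 2. The pairs $(z,t)$, with $t$ a non-real point of the fibre, depend on at most three real parameters. Adding $w^2v$ to $u$, with $v$ small and general, we ensure that $u$ avoids the affine cone over this set whenever $s=0$, $t$ is non-real and $w(t)\ne0$.

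Thus, for small $s$, the maps $f=\rho\circ u$ form a family of morphisms avoiding the bad divisors. The variations $w^2v$ with $v$ vanishing at three given points span $f^*T_X$ at a general point. Hence $f^*T_X\otimes\mathcal O(-2)$ is ample. ∎

We now make the family algebraic. As in the proof of the Nash–Tognoli theorem, the price is a parallel copy.

**Proposition 3.2.** *After an arbitrarily $C^1$-small perturbation of $g$, there are a smooth affine geometrically irreducible variety $\mathcal Z$, a rank 2 bundle $\mathcal V$ on it, and a morphism $f:\mathbb P(\mathcal V)\to X$ avoiding the bad divisors, with the following properties. Let $\Sigma$ be the closure of the image of $f$.*

1. *The real part of $f$ is identified with $g|_{E\times\{0\}}$ if $Z$ is a point, and with $g|_{E\times\{0,s\}}$ for some $s\ne0$ if $Z$ is a circle.*
2. *The map $f$ is an open immersion into $\Sigma$ near the real points, and near all but finitely many fibres. It is an embedding if $Z$ is a point.*

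*The remaining real points of $\Sigma$ form a compact semialgebraic set $S$ of dimension at most 1.*

*Proof.* If $Z$ is a point, take a general real point of $\mathcal M$ near the one given by Lemma 3.1.

Otherwise the lemma gives an embedded annulus in $\mathcal M(\mathbb R)$. After multiplying $\mathcal M$ by $\mathbb P^2$ and choosing a suitable loop in $\mathbb{RP}^2$, its normal bundle is trivial. Let $\overline{\mathcal M}$ be a smooth projective compactification of the component that contains it, and let $m$ be its dimension.

Let $v\in\mathbb R^{m-2}$ be normal coordinates and $t$ the coordinate across the annulus. The two circles $t=0$ and $t=s$ are cut out transversally by $v=0$ and $t(t-s)+|v|^2=0$. The last function extends to $\overline{\mathcal M}(\mathbb R)$ with positive values outside the tubular neighbourhood. The two circles are thus approximated by the whole real locus of a general complete intersection curve $\overline{\mathcal Z}\subset\overline{\mathcal M}$. Take for $\mathcal Z$ an affine neighbourhood of its real points lying over $\mathcal M$. This gives 1. By generality, the curve $\ell_z$ is embedded for every real $z$.

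Let $\Gamma\subset\overline{\mathcal M}\times X$ be the closure of the universal curve. It is irreducible of dimension $m+1$. Hence, for $j\ge1$, the set
$$X_j=\{x\in X:\dim\Gamma_x\ge m-3+j\}$$
has dimension at most $3-j$. Since evaluation is smooth, the real part of $f$ avoids $X_2$.

Consider the triples $(z,x,z')$ in which $z$ is a real parameter, $x\in\ell_z(\mathbb R)\setminus X_2$, and $z'\in\Gamma_x$ is non-real. They form a set of real dimension at most $(m+1)+2(m-3)$, since over $X_1$ two dimensions are lost for $(z,x)$ and two are gained for $z'$. Requiring $\overline{\mathcal Z}$ to contain $z$ and $z'$ imposes $3(m-1)$ real conditions. So no such triple occurs for general $\overline{\mathcal Z}$.

Each point of the real image of $f$ thus has a single preimage in the complete family, and $f$ is an immersion there. This proves 2 at the real points.

For general $z\in\overline{\mathcal Z}$, the curve $\ell_z$ is embedded and misses $X_1$. The members of $\Gamma$ that meet it form a subset of codimension at least 2 in $\overline{\mathcal M}$, which $\overline{\mathcal Z}$ meets only at $z$. The tangent to $\overline{\mathcal Z}$ at $z$ gives a general section of the normal bundle of $\ell_z$, and such a section has no zero. This completes 2. Finally, $S$ is the real locus of a proper closed subset of $\Sigma$. ∎

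## 4. Contracting circles and attaching handles

In this section $X$ is a good model and $N\subset X(\mathbb R)$ is a compact 4-manifold built from handles of index at most 2. By *shrinking* $N$ we mean replacing it with a smaller copy whose complement in $N$ is a collar. We fix a framed submanifold $T\subset\partial N$ of dimension 1 or 2. We say that a compact manifold $Q$ with $\partial Q=T$ *fills* $T$ if, after shrinking $N$ and passing to a good modification away from it, the inclusion of $T$ extends to a map from $Q$ to the exterior.

**Proposition 4.1.** *Let $Q$ be the blow-up of a manifold $Q'$ along a closed connected submanifold $Z\subset\operatorname{int}Q'$ of codimension 2. If $Q$ fills $T$, so does $Q'$.*

*Proof.* By Proposition 2.4 we may assume that $Q$ is embedded in the exterior, with trivial normal bundle. Let $\nu$ be the normal bundle of $Z$ and $E=\mathbb P(\nu)\subset Q$ the exceptional divisor. Apply Proposition 3.2 to $E$, thickened along a field $e$ normal to $Q$, and move $Q$ accordingly. We obtain
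$$\Sigma(\mathbb R)=E\sqcup E'\sqcup S,$$
where $E'$ misses $N\cup Q$. If $Z$ is a point, then $E'$ and $S$ are empty and step (i) is omitted.

**(i) Avoiding $S$.** A spine of $N$ has dimension at most 2, so we can shrink $N$ until it misses $S$. We prolong $Q$ through the collar and make it transverse to $S$. It then meets $S$ in finitely many points $p_i$.

Choose small balls around the $p_i$ that miss $N\cup E\cup E'$. Let $y$ be a general form approximating a smooth function that equals 1 outside these balls and is an equation of $Q$ near each $p_i$. Deform $Q$ slightly so that it lies in $\{y=0\}$ near $Q\cap S$. Let $h$ be a general form vanishing on $\Sigma$, so close to a sum of squares of equations of $\Sigma$ that $Q$ meets $\{h=y=0\}$ only where it lies in $\{y=0\}$.

Blow up the geometrically irreducible surface $\{h=y=0\}$ and resolve. The chart $y=hy'$ is smooth along $y'=0$, and $Q$ lifts by setting $y'=0$. The strict transform of $\Sigma$ misses this chart, because $h$ vanishes on $\Sigma$ and $y$ does not. It therefore meets the lift of $Q$ only in $E$.

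The centre is smooth outside finitely many points and cuts a Cartier divisor on $\Sigma$. So property 2 of Proposition 3.2 is preserved, and no bad divisor meets $N\cup Q\cup E'$ or a general fibre of $\Sigma$. We keep the notation $X$ and $\Sigma$.

**(ii) A disc bundle over $\Sigma$.** Let $X_1$ be a resolution of the blow-up of $\Sigma$. Along $E$, the normal bundle $\mathcal N$ of $\Sigma$ contains $\mathcal O(-1)\oplus\mathbb Re$, where $\mathcal O(-1)$ is the normal bundle of $E$ in $Q$. Approximate these two inclusions by general rational bundle maps $\alpha:\mathcal O(-1)\to\mathcal N$ and $\beta:\mathcal O\to\mathcal N$ with a common denominator. Let $\Delta$ be the total space of $\mathcal V$, and define
$$\Delta\dashrightarrow\mathbb P(\mathcal N)\subset X_1,\qquad x\longmapsto[\alpha(x)+\beta]\ \text{ over the point }f([x]).$$
This map is birational onto its image $\Sigma_1$. Over $E$, it is an open immersion into $\Sigma_1$ near every real $x\neq0$.

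If $Z$ is a point, then $\mathcal N$ has rank 3 and $\alpha,\beta$ are everywhere independent. If $Z$ is a circle, they are dependent along a geometrically irreducible multisection, by Bertini's theorem. After deleting finitely many non-real points of $\mathcal Z$, condition (b) of Proposition 2.3 therefore holds.

**(iii) Gluing.** Let $U$ be a thin open tubular neighbourhood of $E$ in $Q$. Its boundary is the unit circle bundle of $\nu$. For a unit vector $x$, the normal vector $x$ is homotopic to $\alpha(x)+\beta$ through nonzero normal vectors. We perform this homotopy at a small distance from $E$ and then move radially towards $E$. This gives a cylinder in $X_1(\mathbb R)$ from $\partial U$ to the circle bundle $\{|x|=1\}\subset\Sigma_1(\mathbb R)$, meeting $\Sigma_1$ only at its end.

Let $P$ be the union of $N$, $Q\setminus U$ and this cylinder. The normal bundle of $\Sigma_1$ along $P\cap\Sigma_1$ is trivial. Indeed the radial direction is a section, and if $Z$ is a point, the bundle is an orientable bundle over a circle.

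Apply Proposition 2.3. In the new model, the unit disc bundle of $\nu$ in $\Delta(\mathbb R)$ misses $N$ and caps off the cylinder. Together with $Q\setminus U$, this defines a map from $Q'$ to the exterior. Lemma 2.2 makes the model good. ∎

We use the following theorem in dimensions 2 and 3 ([AK2], [BM], [Mi]): *any two closed connected manifolds of the same dimension are related by a finite sequence of blow-ups and blow-downs along closed submanifolds.*

**Theorem 4.2.** *Let $T_1,\dots,T_r\subset\partial N$ be disjoint framed spheres of dimension $k\in\{1,2\}$, each homologous to zero in the exterior of $N$. After shrinking $N$ and passing to a good modification away from it, the inclusion of $N$ extends to an embedding of the manifold obtained by attaching $(k+1)$-handles along the $T_i$.*

*Proof.* The unoriented bordism class of a map is determined by its Stiefel–Whitney numbers ([CF], §17). For a sphere, these depend only on its homology class. So $T=\bigsqcup T_i$ is filled by a union $\bigsqcup(M_i\setminus\text{open disc})$, where the $M_i$ are closed connected $(k+1)$-manifolds. We may move each disc within $M_i$ at will.

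This property persists when we blow up one of the $M_i$, by composing maps. It persists under a blow-down with centre of codimension 2, by Proposition 4.1.

It also persists when we blow down to a point $p$ of a 3-manifold $M$. Choose a circle $C$ through $p$. The blow-up of $\mathrm{Bl}_pM$ along the strict transform of $C$ is also the blow-up of $\mathrm{Bl}_CM$ along the fibre over $p$. So one blow-up and two blow-downs to circles lead from $\mathrm{Bl}_pM$ to $M$.

We may therefore take every $M_i$ to be a sphere, so that $T$ is filled by discs. Proposition 2.4 embeds them with the prescribed framings. ∎

## 5. Nash's conjecture for open 4-manifolds

We proceed in two steps. We first embed a compact 4-manifold in a model, arranging at each stage that the attaching spheres satisfy the hypothesis of Theorem 4.2. We then absorb its exterior.

**Theorem 5.1.** *Every compact 4-manifold $N$ without closed component embeds in the real locus of a smooth projective rational fourfold.*

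*Proof.* Taking a boundary connected sum, we may assume that $N$ is connected. Choose a handle decomposition with one 0-handle and no 4-handle, and let $N_k$ be the union of the handles of index at most $k$.

**(i) The 1-handles and 2-handles.** Let $X_0$ be the blow-up of $\mathbb P^4$ at $r-1$ real points. It is a good model. We have $H_1(X_0(\mathbb R))=(\mathbb Z/2)^r$, and $w_1$ is the sum of the coordinates. For large $r$ there is an injection $H_1(N_2)\to H_1(X_0(\mathbb R))$ compatible with $w_1$. Embed $N_1$ in $X_0(\mathbb R)$ so as to induce the composite
$$H_1(N_1)\to H_1(N_2)\to H_1(X_0(\mathbb R)).$$
The attaching circles are homologous to zero in $X_0(\mathbb R)$. They are also homologous to zero in the exterior, since $N_1$ has a spine of codimension 3. Theorem 4.2 embeds $N_2$ in a good model $X$.

The image of $H^1(X_0(\mathbb R))\to H^1(N_1)$ is the subspace $H^1(N_2)$. A modification away from $N_1$ does not change this image. Indeed the two models are dominated by a third such modification, and both pull-back and Gysin maps commute with restriction to $N_1$. Hence
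$$H^1(X(\mathbb R))\longrightarrow H^1(N_2)\quad\text{is surjective.}\tag{1}$$

**(ii) Changing the embedding.** Let $T_i\subset\partial N_2$ be the attaching spheres of the 3-handles. Let $C_2$ be the space of cellular 2-chains of $N_2$, and $B\subset C_2$ the span of the classes $[T_i]$. Choose a linear projection $\pi:C_2\to B$.

For each 2-handle $\tau$, write $\pi(\tau)$ as a sum of classes $[T_i]$. Take parallel copies of these spheres in an outer collar of $N_2$, at different levels for different $\tau$. Form their connected sum with the core of $\tau$, along disjoint arcs in general position. The spheres have trivial normal bundles, so the new cores induce the same framings.

This gives a new embedding of $N_2$ that is unchanged on $N_1$, so (1) still holds. Under it, a cycle $c$ represents the class previously represented by $c+\pi(c)$. In particular, every $T_i$ is now homologous to zero in $X(\mathbb R)$.

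**(iii) The 3-handles.** Let $Y$ be the exterior of the new $N_2$. By duality, the homology sequence of $(X(\mathbb R),Y)$ reads
$$H^1(X(\mathbb R))\to H^1(N_2)\to H_2(Y)\to H_2(X(\mathbb R)).$$
By (1) the last map is injective. So the $T_i$ are homologous to zero in $Y$, and Theorem 4.2 applies again. ∎

The idea of cutting the exterior into cells by small algebraic hypersurfaces comes from [AK1].

**Lemma 5.2.** *Let $X$ be a model and $N\subset X(\mathbb R)$ a compact 4-manifold. There is a divisor $D\subset X$ such that $(X\setminus D)(\mathbb R)$ is diffeomorphic to the disjoint union of $\operatorname{int}N$ and finitely many copies of $\mathbb R^4$.*

*Proof.* Take a smooth triangulation of $X(\mathbb R)$ in which the exterior $Y$ is a full subcomplex, with barycentric coordinates $\lambda_v$. For the vertices $v$ of $Y$ put $u_v=\lambda_v-\frac1{10}$, and let $\mu=\sum_{v\in Y}\lambda_v$. Then $\operatorname{int}N=\{\mu<1\}$. The set where no $u_v$ vanishes is the union of the regions
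$$R_\sigma=\{u_v>0\text{ for }v\in\sigma,\ \ u_v<0\text{ for the other }v\in Y\},$$
where $\sigma$ is empty or a simplex of $Y$.

For $\sigma\ne\emptyset$, consider on the open star of $\sigma$ the direction towards its barycentre $b$. It strictly decreases $\sum_v(\lambda_v-\lambda_v(b))^2$ away from $b$. For $\sigma=\emptyset$, consider on $\{0<\mu<1\}$ the direction that scales down the coordinates in $Y$ and scales up the others. It strictly decreases $\mu$. In both cases the direction points strictly into $R_\sigma$ along each wall.

At each point, this direction is tangent to the open simplex containing the point. A smooth local extension therefore satisfies the same strict inequalities on all adjacent simplices. A partition of unity gives smooth vector fields $\xi_\sigma$ with these properties.

Smooth the $u_v$ by convolution and then approximate them in the $C^1$ topology by polynomial functions. No new sign pattern appears, and $\xi_\sigma$ still points strictly into the perturbed region $R'_\sigma$.

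For $\sigma\ne\emptyset$, its flow pushes any compact subset of $R'_\sigma$ into a small ball around $b$. So $R'_\sigma\cong\mathbb R^4$, by the Brown–Stallings theorem on monotone unions of open balls. The flow of $\xi_\emptyset$ makes $\{0<\mu<1\}$ a trivial line bundle, each fibre of which enters $R'_\emptyset$ exactly once. So $R'_\emptyset\cong\{\mu<1\}$. Let $D$ be the divisor of zeros of the product of the perturbed functions. ∎

**Theorem 5.3.** *Let $M$ be a nonempty smooth 4-manifold without compact component. Then $M$ is diffeomorphic to the real locus of a smooth affine variety that is rational over $\mathbb R$ if and only if it is diffeomorphic to the interior of a compact manifold with boundary.*

*Proof.* The condition is necessary for any nonsingular real algebraic set ([AK1]). Conversely, let $M=\operatorname{int}N$, and take $X$ and $D$ from Theorem 5.1 and Lemma 5.2.

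Let $\Omega\cong\mathbb R^4$ be one of the extra components. As $X$ is rational, $X(\mathbb R)$ is connected. So $\Omega$ is adjacent to a different component $\Omega'$ at some smooth real point $p$ of $D$. Blow up $p$ and replace $D$ by its strict transform. This joins $\Omega$ to $\Omega'$ along the properly embedded hypersurface $H=\mathbb{RP}^3\setminus\mathbb{RP}^2\cong\mathbb R^3$, and changes nothing else.

Every proper smooth embedding of $\mathbb R^3$ in $\mathbb R^4$ is unknotted ([CKS]). Pushing $H$ into $\Omega$ along a collar, we deduce that $\Omega\cup H\cong H\times[0,\infty)$. Therefore $\Omega'\cup H\cup\Omega\cong\Omega'$.

After finitely many such steps we have $(X\setminus D)(\mathbb R)\cong M$. An affine open subset of $X\setminus D$ containing all its real points is the required variety. ∎

For closed manifolds, these results read as follows.

**Corollary 5.4.** *Let $M$ be a closed connected smooth 4-manifold.*

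1. *The complement of a point in $M$ is diffeomorphic to the real locus of a smooth affine rational variety.*
2. *There is a closed 4-manifold $M'$ such that $M\#M'$ is diffeomorphic to the real locus of a smooth projective rational variety.*
3. *$M$ is homeomorphic to the real locus of a rational variety with at most one singular real point, by a map that is a diffeomorphism outside one point.*

*Proof.* Apply Theorems 5.3 and 5.1 to the complement of an open ball in $M$. This gives 1 and 2. For 3, take the algebraic one-point compactification of the variety in 1 ([BCR], §3.5). It is obtained by an inversion, which is birational. ∎

**Remark 5.5.**

- By the theorem of Viterbo and Eliashberg, the puncture, the summand $M'$ and the singular point in Corollary 5.4 cannot be dispensed with when $M$ is hyperbolic.
- Section 3 is where the dimension matters most. The families of curves there have only one real parameter, and the stray real points of the surface they sweep out can be avoided by a 2-dimensional spine. Neither holds for handles of top index in higher dimensions.
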